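\documentclass[11pt,reqno]{amsart}
\usepackage[scale=0.8,letterpaper]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathscr D}
\newcommand{\E}{\mathscr E}
\newcommand{\Curve}{\mathscr C}
\newcommand{\Par}{\mathscr P}
\newcommand{\Reg}{\mathscr R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf 1}
\newcommand{\qe}{q_{\mathrm e}}
\newcommand{\qi}{q_{\mathrm i}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Prandtl--Batchelor wakes]{Closed Prandtl--Batchelor wakes behind bluff bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

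\begin{abstract}
In 1956, Batchelor proposed that the steady inviscid flow past a bluff body can have a closed wake, made of two eddies of constant vorticity that are separated from the outer stream by vortex sheets. We prove that such flows exist behind the circular cylinder, behind every elliptic cylinder placed broadside to the stream, and behind a larger class of convex bodies. In units of the stream speed and the half-width of the body, there is a wake for every Bernoulli jump $h>0$ and vorticity $\omega>0$ with $h+\omega^2/4<1$. Its boundary is a real-analytic arc that leaves the body tangentially and closes on the axis in a cusp. The solutions form a connected set that bifurcates from potential flow and contains arbitrarily long wakes. To our knowledge, these are the first rigorously constructed Prandtl--Batchelor flows past an obstacle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
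\tableofcontents

\section{Introduction}

A stream passing a blunt obstacle separates from it and leaves a wake. The oldest inviscid description, due to Helmholtz and Kirchhoff, takes the wake to be an infinite region of fluid at rest. Batchelor~\cite{Bat2} proposed instead that it is bounded and filled with recirculating fluid. The Prandtl--Batchelor principle~\cite{Bat1} then requires the vorticity to be constant in each eddy. The Bernoulli constant inside the eddy is lower than outside, so the dividing streamline is a vortex sheet, and it must close on the axis in a cusp.

This model has been studied by asymptotic and numerical methods ever since; see the review~\cite{Che}. Whether the Euler equations actually have such solutions is a two-phase free boundary problem, in which the free boundary meets the fixed one at two unknown points and the eddy degenerates at both. We know of no obstacle for which existence has been proved. In this paper we prove it for a class of bodies that includes the circular cylinder, on an explicit and non-perturbative range of parameters.

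\subsection{The closed wake problem}

We identify $(x,y)$ with $z=x+iy$. Let the body $K$ be a compact convex set with real-analytic boundary that is symmetric in both coordinate axes. The stream runs from left to right. We choose units in which its speed is $1$ and the top of $K$ is $(0,1)$, and we call the rear point $(\ell,0)$. Since the flow is to be symmetric in the $x$-axis, we work in
\[
\Omega:=\{y>0\}\setminus K,\qquad\text{and write}\qquad \Sigma:=\partial K\cap\{y\ge0\}.
\]
Let $z=g(\zeta)=c_K\zeta+O(1/\zeta)$, with $c_K>0$, be the conformal map of $\{|\zeta|>1\}$ onto the exterior of $K$. Writing $\zeta=\rho e^{i\vt}$, we use $\rho>1$ and $0<\vt<\pi$ as coordinates on $\Omega$. Thus $x>0$ exactly when $\vt<\pi/2$, and the potential flow past $K$ is described by
\[
\Psi:=c_K(\rho-1/\rho)\sin\vt .
\]

\begin{definition}
The body $K$ is \emph{bluff} if $|g'(e^{i\vt})|$ is nonincreasing for $0\le\vt\le\pi/2$.
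\end{definition}

The unit disk is bluff. So is every ellipse whose major axis is vertical, since then $g=c_K(\zeta-k/\zeta)$ with $0\le k<1$. For a bluff body, the conformal factor $A:=|g'|^2$ and the abscissa $x$ satisfy
\begin{equation}\label{geometry}
\partial_\vt A\le0\quad\text{in }\Omega\cap\{x>0\},\qquad \partial_\vt x\le0\quad\text{in }\Omega .
\end{equation}
Both follow from the maximum principle. The functions $\partial_\vt\log A$ and $\partial_\vt x$ are harmonic, vanish by symmetry on the straight parts of the respective boundaries, are nonpositive on the curved part, and have nonpositive upper limit at infinity.

We write the velocity as $(-\psi_y,\psi_x)$. The stream function $\psi$ is to be Lipschitz on $\ol\Omega$, and it defines the \emph{eddy}, the \emph{outer flow} and the \emph{sheet}:
\[
\D:=\{\psi>0\},\qquad \E:=\{\psi<0\},\qquad \Gamma:=\Omega\cap\{\psi=0\}.
\]
We ask that $\Gamma$ be a smooth curve separating $\D$ from $\E$, and that $\psi$ be $C^1$ up to $\Gamma$ from each side. Let $\qe$ and $\qi$ be the limits of $|\nabla\psi|$ on $\Gamma$ from $\E$ and from $\D$. Batchelor's problem is
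\begin{subequations}\label{problem}
\begin{alignat}{2}
\Delta\psi&=0&\qquad&\text{in }\E,\\
-\Delta\psi&=\omega&&\text{in }\D,\\
\qe^2-\qi^2&=h&&\text{on }\Gamma,\label{jump}\\
\psi&=0&&\text{on }\partial\Omega,\\
\psi+y&\to0&&\text{as }|z|\to\infty .
\end{alignat}
\end{subequations}
The pressure is $(1-|\nabla\psi|^2)/2$ in $\E$ and $(1-h-|\nabla\psi|^2)/2-\omega\psi$ in $\D$. Condition~\eqref{jump} says that it is continuous, and $h$ is twice the jump in the Bernoulli constant. The potential flow $\psi=-\Psi$, for which $\D$ is empty, solves~\eqref{problem} for all $(h,\omega)$.

\subsection{Statement of results}

Define the parameter region
\[
\Par:=\{(h,\omega): h>0,\ \omega>0,\ h+\omega^2/4<1\}.
\]
Stream functions are compared in the uniform norm.

\begin{theorem}[Closed wakes]\label{main}
For every bluff body $K$ there is a set $\Curve$ of solutions $(h,\omega,\psi)$ of~\eqref{problem} with the following properties.
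\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{main global} \textup{(Global bifurcation)} The projection of $\Curve$ to the $(h,\omega)$-plane is all of $\Par$. Every point of $\Curve$ is joined to the potential flow $(0,0,-\Psi)$ by a compact connected subset of $\Curve\cup\{(0,0,-\Psi)\}$.
\item\label{main shape} \textup{(Shape)} Each solution has exactly one eddy in $\Omega$. It lies in $\{x>0,\ y<1\}$ and has the form
\[
\D=\{1<\rho<\rho_{\mathrm c},\ 0<\vt<\Theta(\rho)\},\qquad \Gamma=\{1<\rho<\rho_{\mathrm c},\ \vt=\Theta(\rho)\},
\]
where $1<\rho_{\mathrm c}<\infty$ and $\Theta>0$ is real analytic. The arc $\Gamma$ has finite length. It runs from a separation point $z_{\mathrm s}=g(e^{i\vt_{\mathrm s}})$ on the rear of the body, with $0<\vt_{\mathrm s}<\pi/2$, to the closure point $a=g(\rho_{\mathrm c})$ on the axis.
\item\label{main cusp} \textup{(Cusps)} The eddy has a cusp at both of these points:
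\[
\lim_{\rho\searrow1}\frac{\vt_{\mathrm s}-\Theta(\rho)}{\rho-1}=+\infty,\qquad
\lim_{\rho\nearrow\rho_{\mathrm c}}\frac{\Theta(\rho)}{\rho_{\mathrm c}-\rho}=0 .
\]
\item\label{main size} \textup{(Size)} We have $|\nabla\Psi|\ge\sqrt h$ at $z_{\mathrm s}$ and at $a$. In particular, $a\to\infty$ as $h\to1$. For the circular cylinder,
\[
\sin\vt_{\mathrm s}\ge\tfrac12\sqrt h,\qquad a\ge(1-\sqrt h)^{-1/2}.
\]
\end{enumerate}
\end{theorem}

Odd reflection gives a flow in the whole exterior of $K$, with two counter-rotating eddies behind the body and none in front of it. The upper limit on $h$ is optimal: by Lemma~\ref{speed lemma}, no solution with $h\ge1$ has the form described in \ref{main shape} and \ref{main cusp}. The restriction on $\omega$ comes from a parallel eddy as wide as the body, for which $\qi=\omega/2$. We do not claim that it is sharp. We also do not address uniqueness, or the viscous question of whether any of these flows is a limit of Navier--Stokes flows.

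Most earlier work on~\eqref{problem} is formal or numerical. When $\omega=0$ the eddy is stagnant, and one has the cusped cavities of Southwell and Vaisey~\cite{SV} and Lighthill~\cite{Lig}, to which hodograph methods apply. Those methods fail once $\omega\ne0$. Childress~\cite{Chi} derived slender-eddy approximations, including cusped eddies behind a thin wedge. Saffman and Tanveer~\cite{ST} computed flows past a plate with a flap, and Turfus~\cite{Tur} past a plate in a channel. Eddies on a plane wall, with no obstacle, were computed by Sadovskii~\cite{Sad} and by Moore, Saffman and Tanveer~\cite{MST}. Eddies behind a circular cylinder with $h=0$ were computed in~\cite{EFHM}.

The rigorous results that we know of omit either the sheet or the separation. Choi, Jeong and Sim~\cite{CJS} and Huang and Tong~\cite{HT} constructed the Sadovskii patch, for which $h=0$ and there is no body; see also~\cite{ACJSW,dPMW}. Acker~\cite{Ack} and Perera~\cite{Per} obtained eddies bounded by a sheet in a bounded container, but these lie in the interior and do not meet the wall. Fei, Gao, Lin and Tao~\cite{FGLT} justified the Prandtl--Batchelor principle for a single eddy filling a disk. Finally, De Silva, Ferrari and Salsa~\cite{DFS1,DFS2} proved that flat free boundaries in~\eqref{problem} are smooth, and we rely on their work.

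\subsection{Outline of the proof and plan of the article}

The strategy comes from Chen, Varholm, Walsh and Wheeler~\cite{CVWW}, who constructed solitary waves that carry a point vortex. They start from an irrotational flow and inject the vortex through the bed, so that it begins on top of its mirror image and with zero strength. They then continue globally in conformal variables, using a monotonicity property to control the family. We apply this scheme at the rear stagnation point of the body.

In Section~\ref{regularized section} we replace the sheet by a thin layer of vorticity. We inject a small bubble of fluid and its mirror image through the wall, by perturbing the boundary condition. At the start of the continuation the bubble carries no vorticity. Its purpose is to keep the family away from the trivial solution, and the perturbation disappears in the limit. The implicit function theorems of~\cite{CVWW} are replaced by a barrier and Leray--Schauder theory. We then prove two monotonicity properties by the reflection method of~\cite{GNN,BN}. One of them uses Ni's device~\cite{Ni} of passing to a higher dimension.

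In Section~\ref{limit section} we let the thickness of the layer tend to zero, in the spirit of~\cite{BCN,LW,Wei2}. Our solutions are not minimizers, so the limit could a priori contain slits or stagnant regions. We exclude these using monotonicity, Weiss's formula~\cite{Wei1}, and a perimeter estimate special to the plane. Section~\ref{geometry section} shows that the eddy survives the limit, is connected, and has cusps. The results that we quote are stated in Appendix~\ref{appendix}.

\subsection{Notation}

We write $s_\pm=\max(\pm s,0)$, $\one_E$ for the indicator of $E$, and $\mathcal H^1$ for arc length. The space $C_0(\ol\Omega)$ consists of continuous functions vanishing at infinity. Until the final proof, we fix $(h_1,\omega_1)\in\Par$ and consider the segment
\[
(h,\omega)=t(h_1,\omega_1),\qquad 0\le t\le1 .
\]
Positive constants $c$ and $C$ depend only on $K$, $h_1$ and $\omega_1$ unless stated otherwise.

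\section{Regularized wakes}\label{regularized section}

In this section we construct a continuum of flows with Lipschitz vorticity, and estimate it uniformly in the regularization parameter $0<\eps\ll1$.

\subsection{Injection through the wall}

Set
\[
F(s):=\frac h2\,\frac{s_+^2}{\eps^2+s^2}+\omega\Big(\sqrt{\eps^2+s_+^2}-\eps\Big),\qquad
f(s):=F'(s)=\frac{h\eps^2s_+}{(\eps^2+s^2)^2}+\frac{\omega s_+}{\sqrt{\eps^2+s^2}} .
\]
The function $f$ is Lipschitz, and $f(s)/s$ is nonincreasing for $s>0$. Moreover,
\begin{equation}\label{f bounds}
2F(s)\le h+2\omega s_+,\qquad 0\le f\le C/\eps,\qquad f(s)\le\omega+\sqrt\eps\quad\text{for }s\ge\sqrt\eps .
\end{equation}
Fix a smooth function $\beta$ that vanishes on $(-\infty,\frac12]$ and increases strictly on $[\frac12,1]$ to $\beta(1)=1$. Define $b:=\beta(\cos\vt)\sin\vt$ on $\Sigma$, and $b:=0$ on the rest of $\partial\Omega$. The regularized problem is
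\begin{equation}\label{regularized}
\Delta\psi+f(\psi)=0\quad\text{in }\Omega,\qquad \psi=\sqrt\eps\,b\quad\text{on }\partial\Omega,\qquad \psi+y\in C_0(\ol\Omega).
\end{equation}
Let $\psi^0$ be its solution for $t=0$, when $f=0$. It is harmonic, has uniformly bounded gradient, and satisfies $\psi^0\ge-\Psi$. The set where it is positive is the injected bubble.

\subsection{Global continuation}

We first build a supersolution that confines the eddy to a bounded part of the shadow of the body. This is where the definition of $\Par$ is used.

\begin{lemma}[Barrier]\label{barrier lemma}
There are a point $(x_*,y_*)\in\Sigma$ with $x_*>0$ and a bounded, relatively closed set $\Reg\subset\Omega\cap\{x\ge x_*,\ y\le y_*\}$ for which the following holds. For all small $\eps$ there is a function $\ol\psi$, depending continuously on $t$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Delta\ol\psi+f(\ol\psi)\le0$ and $\ol\psi<2$ in $\Omega$;
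\item $\ol\psi\ge\sqrt\eps\,b$ on $\partial\Omega$, and $\ol\psi+y\ge0$ outside a bounded set;
\item on $(\Omega\setminus\Reg)\cap\{x\ge x_*\}$, the function $\ol\psi$ is negative and independent of $\eps$ and $t$.
\end{enumerate}
Moreover, $b=0$ on $\{x\le x_*\}$.
\end{lemma}

\begin{proof}
Since $\sqrt{1-h_1}>\omega_1/2$, we can choose $\delta\in(0,1)$ so that $\kappa:=(1-\delta)^{-2}$ satisfies $\kappa h_1<1$ and
\begin{equation}\label{delta choice}
\sqrt{1-\kappa h_1}>\tfrac12\kappa\omega_1(1+\delta).
\end{equation}
Let $V$ solve $V''+\kappa f(V)=0$ with $V(\tau)=\tau$ for $\tau\le0$. It is concave, and
\[
(V')^2=1-2\kappa F(V)\ge1-\kappa h_1-2\kappa\omega_1V_+ .
\]
Hence $V$ reaches the value $\sqrt\eps$ at a time $\tau_\eps=O(\sqrt\eps)$, with slope at least $\sqrt{1-\kappa h_1}-o(1)$. As long as $V\ge\sqrt\eps$, we have $V''\ge-\kappa\omega_1-o(1)$ by~\eqref{f bounds}. It follows from~\eqref{delta choice} that $V\ge\sqrt\eps+c(\tau-\tau_\eps)$ on $[\tau_\eps,1+\delta]$. Thus
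\begin{equation}\label{V bound}
c\tau\le V(\tau)\le\tau\qquad\text{for }0\le\tau\le1+\delta .
\end{equation}

Next, take a smooth, even, compactly supported function that is nonincreasing on $[0,\infty)$ and equals $1$ at the origin. Let $S$ be its bounded harmonic extension to the upper half-plane, so that $S_x<0$ for $x,y>0$. For large $N$, put
\[
p(x,y):=\lambda S\big((x+\ell)/N,\ y/N\big)-y,
\]
where $\lambda$ is the least number for which $p\ge0$ on $K\cap\{y\ge0\}$. Being harmonic, $p$ then vanishes at some $(x_*,y_*)\in\Sigma$. As $N\to\infty$, we have $\lambda\to1$, $(x_*,y_*)\to(0,1)$ and $\nabla(p+y)\to0$ uniformly. We fix $N$ so large that $\lambda\le1+\delta$ and $|\nabla(p+y)|\le\delta$, and that $p>0$ and $x>x_*$ on the support of $b$.

At $(x_*,y_*)$ the vector $\nabla p$ is an inward normal to $K$, and $p_x<0$. Hence $x_*>0$. Since $p_y<0$, and $p_x<0$ for $x>-\ell$, we have $p<0$ on $\{x\ge x_*,\ y>y_*\}$. For large $|x|$ we have $p(x,0)=0$, and therefore $p<0$ for $y>0$. So $\Reg:=\Omega\cap\{p\ge0,\ x\ge x_*\}$ has the stated properties.

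Finally, let $\ol\psi:=V(p)$. Then $\Delta\ol\psi=-\kappa|\nabla p|^2f(\ol\psi)\le-f(\ol\psi)$. The other claims follow from~\eqref{V bound}, because $0\le p+y\le1+\delta$ and $\ol\psi=p$ wherever $p\le0$.
\end{proof}

We call a solution of~\eqref{regularized} \emph{confined} if $\psi^0\le\psi\le\ol\psi$ in $\Omega$ and $\psi<0$ in $\Omega\setminus\Reg$.

\begin{theorem}[Regularized continuum]\label{regularized theorem}
For all small $\eps$ there is a compact connected set $\Curve_\eps$ of pairs $(t,\psi)$, with $\psi$ a confined solution of~\eqref{regularized}, whose projection to the first factor is $[0,1]$.
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the inverse of $-\Delta$ in $\Omega$, with zero data on $\partial\Omega$ and at infinity. Consider the equation
\[
\psi=\psi^0+\mathcal G\big[\one_{\{x>x_*\}}f(\min(\psi,\ol\psi))\big]
\]
for $\psi+y\in C_0(\ol\Omega)$. The source is bounded by $C/\eps$ and vanishes outside $\Reg$. The right-hand side is thus a continuous map of $(t,\psi)$ with precompact range, and Theorem~\ref{LS} gives a continuum of solutions over $[0,1]$.

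Each of them satisfies $\psi\ge\psi^0$. On $\{\psi>\ol\psi\}$ the difference $\psi-\ol\psi$ is subharmonic, so this set is empty by Lemma~\ref{barrier lemma}(ii). In $\Omega\cap\{x<x_*\}$ the function $\psi$ is harmonic with nonpositive boundary values, hence negative. Both truncations are therefore inactive.
\end{proof}

By odd reflection in the axis and Schauder theory, a confined solution is $C^{2+\alpha}$ up to the boundary, including at the corners $(\pm\ell,0)$. It is harmonic outside a fixed disk, and so
\begin{equation}\label{decay}
|\psi+y|\le C/|z|,\qquad |\nabla(\psi+y)|\le C/|z|^2\qquad\text{for large }|z| .
\end{equation}

\subsection{Monotonicity}

For a confined solution, let $a(\psi):=\sup\{x:\psi(x,y)>0\text{ for some }y\}$. The boundary condition gives $\psi_y(\ell,0)>0$, so $a(\psi)>\ell$.

\begin{lemma}[Monotonicity]\label{monotonicity lemma}
Every confined solution satisfies
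\begin{gather}
\partial_\vt(\psi/\sin\vt)\le0\qquad\text{in }\Omega,\label{angular}\\
\psi(x,y)\ge\psi(x',y)\qquad\text{whenever }\ell<x<x'\text{ and }x+x'\ge\ell+a(\psi).\label{horizontal}
\end{gather}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eps$. Both claims come from the same continuity argument. In each case we will have a family of functions $w$ on domains $G\subset\R^n$, depending continuously on a parameter in a connected set, such that:
\begin{itemize}
\item $w\ge0$ and $w\not\equiv0$ on $\partial G$;
\item $w$ and $\nabla w$ are $O(|X|^{-n/2})$ and $O(|X|^{-1-n/2})$ at infinity;
\item $-\Delta w\ge\gamma w$, where $|\gamma|\le C$, and $\gamma=0$ on $\{w<0\}$ outside a fixed ball $B$.
\end{itemize}
Here either $n=4$, or $n=2$ and $G$ lies in the upper half-plane. Extend $w_-$ by zero. Testing with it and using the Sobolev inequality gives
\[
\int|\nabla w_-|^2\le C\int_Bw_-^2\le C|B\cap\{w<0\}|^{1/2}\int|\nabla w_-|^2 .
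\]
Thus $w\ge0$ whenever $|B\cap\{w<0\}|$ is small. If $w\ge0$, then $w>0$ in $G$ by the strong maximum principle, so this measure is small for all nearby parameters. The set of parameters for which $w\ge0$ is therefore open and closed, and it suffices to find one of them.

For~\eqref{angular}, regard $\rho$ as $|X|$ for $X\in\R^4$, and $\vt$ as the angle between $X$ and the $X_1$-axis. Put $\eta:=\rho\sin\vt$ and $v:=\psi/\eta$. Then $v$ is Lipschitz, $v=\sqrt\eps\,\beta(X_1)$ on $|X|=1$, and
\[
-\Delta_Xv=\mathcal N(X,v):=\one_{\{\vt<\pi/2\}}\,A\,\frac{f(\eta v)}{\eta}\qquad\text{for }|X|>1 .
\]
The equation holds weakly across the axis, which has codimension three. The function $\mathcal N(X,s)$ is uniformly Lipschitz in $s$ and vanishes for $s\le0$. For fixed $\rho$ and $s$ it is nonincreasing in $\vt$, by~\eqref{geometry} and the monotonicity of $f(s)/s$.

For a unit vector $e$ with $e_1>0$, let $X^e:=X-2(X\cdot e)e$, and set
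\[
w(X):=v(X)-v(X^e)\qquad\text{on }G:=\{|X|>1,\ X\cdot e>0\}.
\]
On $G$ we have $\vt(X^e)>\vt(X)$. Hence $w\ge0$ on $\partial G$, with $w(1,0,0,0)>0$, and
\[
-\Delta w\ge\mathcal N(X^e,v(X))-\mathcal N(X^e,v(X^e)).
\]
Where $w<0$, the right-hand side vanishes unless $v(X^e)>0$, which confines $X$ to a fixed ball. For $e=(1,0,0,0)$ it vanishes identically, so $w\ge0$. We conclude that $w\ge0$ for all $e$. Any two points with the same $\rho$ and different $\vt$ are exchanged by one of these reflections, and~\eqref{angular} follows.

For~\eqref{horizontal}, let $\lambda\ge(\ell+a(\psi))/2$, and let $K^\lambda$ be the reflection of $K$ in the line $x=\lambda$. Set
\[
w(x,y):=\psi(2\lambda-x,y)-\psi(x,y)\qquad\text{on }G:=\{x>\lambda,\ y>0\}\setminus K^\lambda .
\]
Since $K^\lambda\subset\{x\ge a(\psi)\}$, on its boundary we have $\psi\le0$. There $w\ge0$, with strict inequality where the reflected datum is positive. Also $-\Delta w=f(\psi+w)-f(\psi)$, and where $w<0$ this vanishes unless $\psi>0$. For $\lambda\ge a(\psi)$ the function $w$ is superharmonic, hence nonnegative. So $w\ge0$ for all these $\lambda$, and we take $\lambda=(x+x')/2$.
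\end{proof}

\subsection{Uniform regularity}

The next estimate combines a boundary barrier with a classical maximum principle for the pressure; compare~\cite{Spe}.

\begin{lemma}[Gradient bound]\label{gradient lemma}
Every confined solution satisfies $|\nabla\psi|\le C$ and $\int_\Omega f(\psi)\le C$.
\end{lemma}

\begin{proof}
We first bound $\nabla\psi$ on $\Sigma$. The tangential derivative is $O(\sqrt\eps)$, and the inequality $\psi\ge\psi^0$ bounds $\psi_\rho$ from below. For the upper bound, let $U$ solve $U''+f(U)=0$ with $U(0)=0$ and $U'(0)=k$. By~\eqref{f bounds}, $(U')^2\ge k^2-1-4kT$ on $[0,T]$. So for any $T\ge1$ we can choose $k=k(T)$ such that $1\le U'\le k$ there.

The inverse function then has $0<(U^{-1})'\le1$ and $|(U^{-1})''|\le C/\eps$. The odd extension of $U^{-1}(\sqrt\eps\,b)$ to $\partial K$ is therefore bounded in $C^{1,1}$, uniformly in $\eps$ and $T$. Its bounded harmonic extension $p_0$ satisfies $0\le p_0\le1$ and $|\nabla p_0|\le C$ in $\Omega$, with $C$ independent of $T$. Choose $m\ge2/\log2$ so large that $p_1:=p_0+m\log\rho$ has $|\nabla p_1|\ge1$ on $\Omega':=\Omega\cap\{\rho<2\}$. Now fix $T:=m+3$.

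For $0\le\tau\le2$, the function $U(p_1+\tau)$ is a supersolution in $\Omega'$. It exceeds $\psi$ on $\partial\Omega'$ if $\tau>0$, and everywhere if $\tau=2$, because $\psi<2$. Decreasing $\tau$ and using the strong maximum principle, we find $\psi\le U(p_1)$ in $\Omega'$. Equality holds on $\Sigma$, so $\psi_\rho\le C$ there.

Now let $P:=|\nabla\psi|^2+2F(\psi)$. We have $\nabla P=2(D^2\psi+f)\nabla\psi$ and $\Delta P=2|D^2\psi|^2-2f^2$. In particular $P$ is $C^2$ in $\Omega$. From
\[
|D^2\psi|^2|\nabla\psi|^2\ge|\tfrac12\nabla P-f\nabla\psi|^2\ge f^2|\nabla\psi|^2-f\,\nabla\psi\cdot\nabla P
\]
we obtain
\[
\Delta P+\frac{2f}{|\nabla\psi|^2}\nabla\psi\cdot\nabla P\ge0\qquad\text{wherever }\nabla\psi\ne0 .
\]
On the axis, $P_y=2\psi_x\psi_{xy}-2\psi_y\psi_{xx}=0$, and at infinity $P\to1$. Suppose that $\sup P$ exceeded each of $1$, $2F(2)$ and $\max_\Sigma P$. It would be attained on a compact set that avoids $\Sigma$ and on which $\nabla\psi\ne0$. By the strong maximum principle and the Hopf lemma this set would be open in $\ol\Omega$, which is absurd. Hence $P\le C$. The bound on $\int f(\psi)$ follows from the divergence theorem on a fixed bounded set containing $\Reg$.
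\end{proof}

\section{The vortex sheet limit}\label{limit section}

We now send $\eps\to0$. By~\eqref{decay} and Lemma~\ref{gradient lemma}, the sets $\Curve_\eps$ lie in one compact metric space. By Theorem~\ref{Blaschke}, along a sequence $\eps_n\to0$ they converge to a compact connected set $\Curve(h_1,\omega_1)$, which still projects onto $[0,1]$.

In this section and the next, we fix a point $(t,\psi)$ of this set. It is the limit of a sequence $(t_n,\psi_n)\in\Curve_{\eps_n}$, with parameters $(h_n,\omega_n)$ and nonlinearities $f_n=F_n'$. The function $\psi$ is Lipschitz and superharmonic. It vanishes on $\partial\Omega$ and satisfies $\psi\ge-\Psi$, \eqref{decay} and~\eqref{angular}. It is negative outside $\Reg$, by Lemma~\ref{barrier lemma}(iii) and the strong maximum principle.

Define $\D$, $\E$ and $\Gamma$ as in the introduction. Then $\Delta\psi=0$ in $\E$, and $-\Delta\psi=\omega$ in $\D$ because $f_n(\psi_n)\to\omega$ locally uniformly there. By~\eqref{angular},
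\begin{equation}\label{E form}
\E=\{\vt>\Theta^*(\rho)\}\qquad\text{for a function }0\le\Theta^*<\pi/2 .
\end{equation}
In particular, $\E$ is connected. Likewise, any point of $\D$ is joined to the axis within $\D$ by an arc on which $\rho$ is constant.

\subsection{Compactness}

We will use the following fact twice. If uniformly Lipschitz superharmonic functions $w_n$ converge locally uniformly to $w$, then $\nabla w_n\to\nabla w$ in $L^2_{\mathrm{loc}}$. To see this, test $\Delta(w_n-w)$, which has locally bounded mass, against a cutoff times $w_n-w$.

The momentum equation for the regularized flow reads $\dive T_n=0$, where
\[
T_n:=2\nabla\psi_n\otimes\nabla\psi_n-\big(|\nabla\psi_n|^2-2F_n(\psi_n)\big)I .
\]
Let $\chi:=\one_\D$, and let $\mu:=-\Delta\psi$, a nonnegative measure on $\Omega$.

\begin{lemma}[Limiting stress]\label{stress lemma}
Along a subsequence, $T_n$ converges in $L^1$ on bounded subsets of $\Omega$ to
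\[
T:=2\nabla\psi\otimes\nabla\psi-\big(|\nabla\psi|^2-h\chi-2\omega\psi_+\big)I,
\]
and so $\dive T=0$. If $t=0$, then $\D$ is empty. If $t>0$, then $\D$ has finite perimeter and
\begin{equation}\label{perimeter}
h|D\chi|\le C\mu\qquad\text{in }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
The gradients converge by the remark above. If $t=0$, then $F_n(\psi_n)\to0$ uniformly. Moreover, $\psi$ is harmonic in the bounded set $\D$ and vanishes on its boundary, so $\D$ is empty.

Let $t>0$, and put $\chi_n:=(\psi_n)_+^2/(\eps_n^2+\psi_n^2)$. Then
\[
h_n|\nabla\chi_n|\le2f_n(\psi_n)|\nabla\psi_n|\le Cf_n(\psi_n).
\]
By Lemma~\ref{gradient lemma}, $\chi_n$ is bounded in $BV(\Omega)$. Along a subsequence it converges a.e.\ to some $\tilde\chi$ that satisfies~\eqref{perimeter}, and then $2F_n(\psi_n)\to h\tilde\chi+2\omega\psi_+$. It remains to show that $\tilde\chi=\chi$ a.e.

Clearly $\tilde\chi=1$ on $\D$ and $\tilde\chi=0$ on $\E$. For each $\delta>0$, on $\{\delta<\chi_n<1-\delta\}$ we have $f_n(\psi_n)\ge c_\delta h_n/\eps_n$, so the measure of this set tends to zero. Hence $\tilde\chi$ takes only the values $0$ and $1$. As $f_n(\psi_n)\ge\omega_n\chi_n$, we also have $\mu\ge\omega\tilde\chi$.

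Now $\chi_n\to1$ at a point exactly when $\psi_n/\eps_n\to+\infty$ there. By~\eqref{angular}, this property persists when $\vt$ is decreased. So $\tilde\chi$ is the indicator of a set $\{\vt<\tilde\Theta(\rho)\}$, where $\tilde\Theta(\rho)=\int\tilde\chi\,d\vt$ has bounded variation. Replacing $\tilde\Theta$ by the smaller of its one-sided limits makes this set open. In it we have $\psi\ge0$ and $-\Delta\psi\ge\omega>0$, hence $\psi>0$.
\end{proof}

\subsection{Blow-up limits}

Extend $\psi$ and $\chi$ by zero outside $\Omega$. Let $z_0\in\ol\Omega\setminus\{(\pm\ell,0)\}$ be a zero of $\psi$. A \emph{blow-up} at $z_0$ is a locally uniform limit $\psi_0$ of $\psi(z_0+rz)/r$ along a sequence $r\to0$.

If $z_0\in\Omega$, the Lipschitz bound gives $\mu(B_r(z_0))\le Cr$. In view of~\eqref{perimeter}, we may then assume that $\chi(z_0+rz)$ converges in $L^1_{\mathrm{loc}}$ to an indicator function $\chi_0$. The rescaled gradients converge in $L^2_{\mathrm{loc}}$.

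\begin{lemma}[Classification]\label{classification lemma}
If $z_0\in\partial\Omega$, every blow-up is linear in the inner half-plane. If $z_0\in\Omega$, then all blow-ups at $z_0$ are of the same one of the following types, where $\nu$ is a unit vector:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $\psi_0=\qi(z\cdot\nu)_--\qe(z\cdot\nu)_+$ and $\chi_0=\one_{\{z\cdot\nu<0\}}$, with $\qi\ge0$ and $\qe=\sqrt{\qi^2+h}$;
\item $\psi_0=-\alpha|z\cdot\nu|$ with $\alpha\ge0$, and $\chi_0=0$;
\item $\psi_0=0$ and $\chi_0=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate $z_0$ to the origin, and let $\psi_r$ denote the radial derivative. For a.e.\ small $r$, integrating $\dive(T_nz)=\operatorname{tr}T_n$ over $\Omega\cap B_r$ and passing to the limit gives
\[
2h\int_{B_r}\chi=r\int_{\partial B_r}\big(2\psi_r^2-|\nabla\psi|^2+h\chi\big)+O(r^3).
\]
When $z_0\in\partial\Omega$, the wall contributes only to the error. Indeed, the normal component of $z$ on the wall is $O(r^2)$, and the tangential derivative of $\psi_n$ tends to zero. Testing the equations in $\D$ and $\E$ with $(\psi-\delta)_+$ and $(\psi+\delta)_-$, and letting $\delta\to0$, we also find
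\[
\int_{B_r}|\nabla\psi|^2=\int_{\partial B_r}\psi\psi_r+O(r^3).
\]
It follows that the bounded function
\[
W(r):=\frac1{r^2}\int_{B_r}\big(|\nabla\psi|^2-h\chi\big)-\frac1{r^3}\int_{\partial B_r}\psi^2
\qquad\text{satisfies}\qquad
W'(r)=\frac2{r^2}\int_{\partial B_r}\Big(\psi_r-\frac\psi r\Big)^2+O(1).
\]
Thus $W(0^+)$ exists, and $|z|^{-4}(z\cdot\nabla\psi-\psi)^2$ is integrable near $0$. Every blow-up is therefore homogeneous of degree one. It is also harmonic where it does not vanish. So each component of $\{\psi_0\ne0\}$ is a half-plane on which $\psi_0$ is linear. This proves the claim for $z_0\in\partial\Omega$.

Let $z_0\in\Omega$. Then $\psi_0$ is superharmonic, $\chi_0=1$ where $\psi_0>0$, and $\chi_0=0$ where $\psi_0<0$. Moreover, the tensor
\[
T_0:=2\nabla\psi_0\otimes\nabla\psi_0-(|\nabla\psi_0|^2-h\chi_0)I
\]
is divergence free. On an open half-plane where $\psi_0=0$, this makes $\chi_0$ constant; if $h=0$, then $\chi_0=0$ in any case. If $\psi_0\equiv0$, then $\chi_0$ is constant on the whole plane.

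We conclude that there is a line $\{z\cdot\nu=0\}$ on each side of which $\psi_0$ is linear and $\chi_0$ is constant. The normal stress $\nu\cdot T_0\nu=|\nabla\psi_0|^2+h\chi_0$ is the same on both sides. If $\chi_0$ takes both values, we have type~I. If $\chi_0=0$, we have type~II. If $\chi_0=1$, then $\psi_0=\alpha|z\cdot\nu|$ with $\alpha\ge0$, and superharmonicity forces $\alpha=0$.

Finally, $W(0^+)=-h\int_{B_1}\chi_0$, which determines the type when $h>0$. When $h=0$, only type~II occurs.
\end{proof}

Type~II with $\alpha>0$ describes a sheet with outer flow on both sides. It is excluded by monotonicity.

\begin{lemma}[No slits]\label{slit lemma}
There is no point of $\Gamma$ at which every blow-up is of type~II with $\alpha>0$.
\end{lemma}

\begin{proof}
Suppose that $z_0$, with coordinates $(\rho_0,\vt_0)$, is such a point. By~\eqref{angular}, each blow-up is nonincreasing in the $\vt$-direction, so $\nu$ is parallel to the $\rho$-direction. Hence $\psi(\rho,\vt_0)<0$ for all $\rho\ne\rho_0$ close to $\rho_0$. In other words, $\Theta^*(\rho)<\vt_0$ for these $\rho$, while $\Theta^*(\rho_0)\ge\vt_0$.

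If $\Theta^*(\rho_0)=\vt_0$, then $\psi$ is harmonic near $z_0$ in $\{\vt>\vt_0\}$. The blow-ups are then harmonic in the corresponding half-plane, whereas $-\alpha|z\cdot\nu|$ is not.

If $\Theta^*(\rho_0)>\vt_0$, consider the point $(\rho_0,\Theta^*(\rho_0))$. Near it, in the conformal coordinates $(\log\rho,\vt)$, the set $\E$ is a disk slit along a radius. The function $-\psi$ is positive and harmonic in this slit disk and vanishes at the tip. By comparison, it is at least a positive multiple of $\sqrt s$ at distance $s$ ahead of the tip. This contradicts the Lipschitz bound.
\end{proof}

\subsection{Regularity of the sheet}

\begin{theorem}[Classical solutions]\label{regularity theorem}
If $t=0$, then $\psi=-\Psi$. If $t>0$, then $\Gamma=\Omega\cap\partial\E=\Omega\cap\partial\D$ is a real-analytic curve, possibly empty or disconnected. The function $\psi$ is analytic up to $\Gamma$ from each side and solves~\eqref{problem}.
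\end{theorem}

\begin{proof}
\emph{Step 1: $\Omega\cap\partial\E\subset\ol\D$.} Otherwise some point of $\Omega\cap\partial\E$ has a neighborhood disjoint from $\D$. In this neighborhood there is a point of $\partial\E$ that is touched by a disk contained in $\E$. Its blow-ups have $\chi_0=0$, and they are nonzero by the Hopf lemma. This contradicts Lemma~\ref{slit lemma}.

If $t=0$, then $\D$ is empty, so $\E=\Omega$ and $\psi=-\Psi$. From now on, let $t>0$.

\emph{Step 2: nondegeneracy.} Let $z_0\in\Omega\cap\partial\E$ and $r<\dist(z_0,\partial\Omega)$. Each circle $\partial B_s(z_0)$ with $s<r$ meets $\E$, which is connected and unbounded. It also meets $\D$, because there are points of $\D$ arbitrarily close to $z_0$, and they are joined to the axis within $\D$. Both sets are open. Slicing by circles gives $|D\chi|(B_r(z_0))\ge2r$, so by~\eqref{perimeter},
\begin{equation}\label{nondegenerate}
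\mu(B_r(z_0))\ge chr .
\end{equation}
Consequently no blow-up at $z_0$ vanishes identically. By Lemmas~\ref{classification lemma} and~\ref{slit lemma}, all of them are of type~I.

\emph{Step 3: no stagnant regions.} Since $\psi$ is superharmonic, it is either positive or identically zero on each component of the interior of $\Omega\setminus\E$. Suppose that it vanishes on such a component. Then a disk contained in that component touches $\Omega\cap\partial\E$. At the point of contact, the blow-ups have $\psi_0=0$ and $\chi_0=0$ on a half-plane, which is impossible for type~I. So the interior of $\Omega\setminus\E$ is $\D$, and $\Gamma=\Omega\cap\partial\E=\Omega\cap\partial\D$.

\emph{Step 4: $u:=-\psi/\sqrt h$ is a viscosity solution of~\eqref{model}.} Suppose that a comparison function touches $u$ at a point of $\Gamma$. After blowing up, the two functions become
\[
\alpha'(z\cdot\nu')_+-\gamma'(z\cdot\nu')_-\qquad\text{and}\qquad\alpha(z\cdot\nu)_+-\gamma(z\cdot\nu)_- ,
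\]
respectively, where $\alpha,\alpha'>0$, $\gamma,\gamma'\ge0$ and $\alpha^2-\gamma^2=1$. These are ordered, so $\nu'=\nu$. If the touching is from below, then $\alpha'\le\alpha$ and $\gamma'\ge\gamma$, whence $\alpha'^2-\gamma'^2\le1$. If it is from above, the inequalities are reversed.

\emph{Step 5: flatness.} Fix $z_0\in\Gamma$, a blow-up $\psi_0$ there with normal $\nu$, and $\delta>0$. By uniform convergence, the rescalings of $\E$ eventually contain $B_1\cap\{z\cdot\nu>\delta\}$. We claim that they eventually avoid $B_1\cap\{z\cdot\nu\le-\delta\}$.

If not, points of the rescaled $\E$ accumulate at some $z_1$ with $z_1\cdot\nu\le-\delta$. Since $\chi_0=1$ near $z_1$, so do points of the rescaled $\D$, and hence of the rescaled $\Gamma$. Passing to the limit in~\eqref{nondegenerate}, we see that $\psi_0$ is not harmonic near $z_1$. This is a contradiction.

Theorem~\ref{DFS} now applies to a small rescaling of $u$, and shows that $\Gamma$ is analytic near $z_0$. The harmonic functions $\psi$ in $\E$ and $\psi+\omega y^2/2$ in $\D$ have analytic boundary values, so they extend across $\Gamma$. Condition~\eqref{jump} can then be read off from the blow-ups.
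\end{proof}

\section{Geometry of the wake}\label{geometry section}

Throughout this section $t>0$. We have yet to show that the eddy is nonempty, and to determine its shape.

\subsection{Attachment}

A thin part of the regularized eddy could collapse onto the wall in the limit. The next lemma lets us detect this.

\begin{lemma}[Wall stress]\label{wall lemma}
Let $B$ be a small disk centered on $\partial\Omega$, away from the corners, with $B\cap\Omega\subset\E$. Let $\mathbf n$ be the unit normal to $\partial\Omega$. Then
\[
(\partial_{\mathbf n}\psi_n)^2+2F_n(\psi_n)\to(\partial_{\mathbf n}\psi)^2
\]
in the sense of distributions on $B\cap\partial\Omega$.
\end{lemma}

\begin{proof}
Test $\dive T_n=0$ with a vector field that is supported in $B$ and normal to the wall. The boundary term involves $\mathbf n\cdot T_n\mathbf n$, which equals $(\partial_{\mathbf n}\psi_n)^2+2F_n(\psi_n)+O(\eps_n)$. The interior term converges by Lemma~\ref{stress lemma}. In $B\cap\Omega$, the function $\psi$ is harmonic and smooth up to the wall. So we may integrate by parts again, and on the wall $\mathbf n\cdot T\mathbf n=(\partial_{\mathbf n}\psi)^2$.
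\end{proof}

\begin{lemma}[Attachment]\label{attachment lemma}
The eddy is nonempty. If $a:=\sup_\D x=g(\rho_{\mathrm c})$, then $\D$ meets the arc $\{\rho=\rho_0\}$ exactly when $1<\rho_0<\rho_{\mathrm c}$.
\end{lemma}

\begin{proof}
If $\D$ were empty, then so would be $\Gamma$, and $\psi=-\Psi$. On the arc where $b>0$, we have $2F_n(\sqrt{\eps_n}\,b)\to h$. Lemma~\ref{wall lemma} would then give $|\nabla\Psi|^2\ge h$ on that arc. This is false near the stagnation point $(\ell,0)$.

By~\eqref{angular}, each point of $\D$ lies in a sector $\{|\rho-\rho'|<\delta,\ 0<\vt<\vt'\}\subset\D$. By~\eqref{geometry}, the foot $g(\rho')$ of the sector is at least the abscissa of the point. Hence $a>\ell$, there are such sectors with feet arbitrarily close to $a$, and $\D\subset\{\rho<\rho_{\mathrm c}\}$. The same reasoning applies to $\psi_n$ and $a_n:=a(\psi_n)$.

We claim that $a_n\to a$. Clearly $\liminf a_n\ge a$. Suppose that $a_n\to a_\infty>a$ along a subsequence, and put $x_0:=\max(a,(\ell+a_\infty)/2)<a_\infty$. By~\eqref{horizontal}, $\partial_y\psi_n(x,0)$ is nonincreasing for $x>(\ell+a_n)/2$. It is nonnegative at points arbitrarily close to $a_n$. So its square is nonincreasing on $((\ell+a_n)/2,a_n)$. As $F_n(\psi_n)=0$ on the axis, Lemma~\ref{wall lemma} shows that $\psi_y(x,0)^2$ is nonincreasing on $(x_0,a_\infty)$.

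On the other hand, in the quadrant $\{x>x_0,\ y>0\}$ both $\psi$ and $\psi_x$ are harmonic, nonpositive and zero on the axis. Neither vanishes identically, since $\psi+y\ge y-\Psi>0$ and $\psi+y\to0$ at infinity. By the Hopf lemma, $\psi_y<0$ and $\psi_{xy}<0$ on the axis. So $\psi_y(x,0)^2$ is strictly increasing, and this contradiction proves the claim.

We may now pass to the limit in~\eqref{horizontal}, obtaining $\psi(x,y)\ge\psi(x',y)$ for $\ell<x<x'$ with $x+x'>\ell+a$. Take $x'$ to be the foot of a sector close to $a$. Then $\D$ contains a rectangle $(\ell+a-x',x')\times(0,y_0)$ for some $y_0>0$. Letting $x'\to a$ finishes the proof.
\end{proof}

\begin{lemma}[Graph property]\label{graph lemma}
The sets $\D$ and $\Gamma$ have the form stated in Theorem~\ref{main}\ref{main shape}, with $\Theta$ real analytic. The curve $\Gamma$ has finite length, $\Theta(\rho_{\mathrm c}^-)=0$, and $\vt_{\mathrm s}:=\Theta(1^+)$ exists and is less than $\pi/2$.
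\end{lemma}

\begin{proof}
We first show that $\Gamma$ is nowhere tangent to the $\vt$-direction. By~\eqref{angular}, the function $Y:=\psi\cos\vt-\psi_\vt\sin\vt$ is nonnegative on both sides of $\Gamma$. At a point of tangency, $\psi=\psi_\vt=Y=0$ from both sides, and
\[
\psi_\rho Y_\rho=|\nabla_\zeta\psi|^2\cos\vt-\tfrac12\sin\vt\,\partial_\vt|\nabla_\zeta\psi|^2 .
\]
Moving normally into $\E$, the function $\psi$ decreases and $Y$ does not. Moving into $\D$, neither decreases. So this quantity is nonpositive on the side of $\E$ and nonnegative on the side of $\D$.

By~\eqref{jump}, the jump of $|\nabla_\zeta\psi|^2$ across $\Gamma$ is $hA$, and $\partial_\vt$ is a tangential derivative at the point. Subtracting, we get
\[
h\big(A\cos\vt-\tfrac12A_\vt\sin\vt\big)\le0 .
\]
This contradicts~\eqref{geometry}, since $\vt<\pi/2$ on $\Gamma$.

Together with~\eqref{angular} and Lemma~\ref{attachment lemma}, transversality shows that $\Gamma$ is an analytic graph over $(1,\rho_{\mathrm c})$, with $\D$ beneath it. Its length is $|D\chi|(\Omega)<\infty$, so it has two endpoints. Neither lies in $\Omega$, because $\Gamma$ is closed in $\Omega$. Hence $\Theta(\rho_{\mathrm c}^-)=0$. Finally, $\vt_{\mathrm s}<\pi/2$ because $x\ge x_*>0$ on $\Gamma$.
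\end{proof}

\subsection{Separation and closure}

The function $\psi_-$, extended by zero, is subharmonic in the plane. On $\Gamma$ its Laplacian is $\qe\mathcal H^1$, and $\qe\ge\sqrt h$. If $z_0$ is an endpoint of $\Gamma$, it follows that
\begin{equation}\label{mass}
\Delta\psi_-(B_r(z_0))\ge\sqrt h\,r\qquad\text{for small }r .
\end{equation}

\begin{lemma}[Cusps]\label{cusp lemma}
We have $\vt_{\mathrm s}>0$, and Theorem~\ref{main}\ref{main cusp} holds.
\end{lemma}

\begin{proof}
The left-hand side of~\eqref{mass} is at most $C\sup_{B_{2r}(z_0)}\psi_-$. Near $(\ell,0)$ we have $\psi_-\le\Psi\le C|z-\ell|^2$. So $(\ell,0)$ is not an endpoint, and $\vt_{\mathrm s}>0$.

At either endpoint, Lemma~\ref{classification lemma} and~\eqref{mass} show that every blow-up is a strictly negative multiple of the distance to the tangent line of the wall. Hence every nontangential cone with vertex $z_0$ is contained in $\E$ near $z_0$. Since $\E=\{\vt>\Theta(\rho)\}$ for $1<\rho<\rho_{\mathrm c}$, this gives both limits.
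\end{proof}

The last lemma does not depend on how the solution was constructed.

\begin{lemma}[Speed at the cusps]\label{speed lemma}
Let $\psi$ be any solution of~\eqref{problem} with $h>0$ that has the form described in Theorem~\ref{main}\ref{main shape} and \ref{main cusp}. Then $|\nabla\Psi|\ge\sqrt h$ at $z_{\mathrm s}$ and at $a$. In particular, $h<1$.
\end{lemma}

\begin{proof}
The maximum principle in $\E$ gives $\psi_-\le\Psi$. Let $z_0$ be an endpoint of $\Gamma$. Because of the cusp, any blow-up of $\psi_-$ at $z_0$ is harmonic in the open inner half-plane. It is also Lipschitz and vanishes on the boundary line. So it is $\alpha$ times the distance to that line, with $\alpha\le|\nabla\Psi(z_0)|$, and its Laplacian is $\alpha\mathcal H^1$ on the line.

The rescalings of $\Gamma\cap B_r(z_0)$ have length at least $1$, and they concentrate on a segment of the line of length $1$. As $\qe\ge\sqrt h$, weak convergence of the Laplacians gives $\alpha\ge\sqrt h$.

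Finally, $y-\Psi$ is positive and harmonic in $\Omega$ and vanishes on the axis. By the Hopf lemma, $|\nabla\Psi|=\Psi_y<1$ at $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Curve$ consist of all triples $(th_1,t\omega_1,\psi)$ with $(h_1,\omega_1)\in\Par$, $(t,\psi)\in\Curve(h_1,\omega_1)$ and $t>0$. By Theorem~\ref{regularity theorem}, these solve~\eqref{problem}. Each set $\Curve(h_1,\omega_1)$ is compact and connected, and it projects onto $[0,1]$. By the same theorem, its only point with $t=0$ is the potential flow. This proves~\ref{main global}.

Parts~\ref{main shape} and~\ref{main cusp} follow from Lemmas~\ref{graph lemma} and~\ref{cusp lemma}, together with the inclusion $\D\subset\Reg$. The first claim of~\ref{main size} is Lemma~\ref{speed lemma}. Since $|\nabla\Psi|$ is continuous and less than $1$ on $[\ell,\infty)\times\{0\}$, it forces $a\to\infty$ as $h\to1$. For the unit disk, $|\nabla\Psi|$ equals $2\sin\vt$ on $\Sigma$ and $1-x^{-2}$ on the axis, which gives the two explicit bounds.
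\end{proof}

\appendix

\section{Quoted results}\label{appendix}

The first result is the Leray--Schauder continuation principle~\cite{LS,Bro}.

\begin{theorem}\label{LS}
Let $X$ be a Banach space, and let $\mathcal T\colon[0,1]\times X\to X$ be continuous with precompact range. Then $\{(t,u):u=\mathcal T(t,u)\}$ contains a compact connected set that projects onto $[0,1]$.
\end{theorem}

The second is a standard fact about limits of continua; see~\cite[Chapter~I]{Why}.

\begin{theorem}\label{Blaschke}
Every sequence of nonempty compact connected subsets of a compact metric space has a subsequence that converges in the Hausdorff metric. The limit is compact and connected.
\end{theorem}

Finally, for constants $f_\pm$, consider the two-phase problem
\begin{equation}\label{model}
\Delta u=f_+\ \text{ in }\{u>0\},\qquad \Delta u=f_-\ \text{ in }\operatorname{int}\{u\le0\},\qquad (u_\nu^+)^2-(u_\nu^-)^2=1\ \text{ on }\partial\{u>0\},
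\end{equation}
where $u_\nu^\pm$ are the normal derivatives from the two phases. By a comparison function we mean a continuous $v$ that is $C^2$ up to the boundary in each of its phases, has a $C^2$ free boundary, and has $v_\nu^+\ne0$. A continuous $u$ that solves the two equations in its phases is a viscosity solution in the sense of~\cite[Section~2]{DFS1} if the following holds. Whenever a comparison function touches $u$ from below at a free boundary point, $(v_\nu^+)^2-(v_\nu^-)^2\le1$ there. Whenever one touches from above, $(v_\nu^+)^2-(v_\nu^-)^2\ge1$ there.

In the next theorem, $C^{1,\gamma}$ regularity is~\cite[Theorem~1.1]{DFS1}. The improvement to $C^{2,\gamma}$, and then to analyticity by the method of~\cite{KNS}, is proved in~\cite{DFS2}.

\begin{theorem}\label{DFS}
For every $L>0$ there is a $\delta>0$ with the following property. Let $u$ be a viscosity solution of~\eqref{model} in $B_1\subset\R^2$ with $|\nabla u|\le L$ and $|f_\pm|\le L$. Suppose that, for some unit vector $\nu$,
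\[
B_1\cap\{z\cdot\nu\le-\delta\}\subset B_1\cap\{u\le0\}\subset\{z\cdot\nu\le\delta\}.
\]
Then $\partial\{u>0\}$ is a real-analytic curve in $B_{1/2}$.
\end{theorem}

\end{document}
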